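\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=2.65cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Limits of contact structures in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
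\maketitle

\begin{abstract}
We study the $C^0$-closure of contact structures in dimension at least five, taken in the space of almost contact structures, so that the conformal symplectic classes converge together with the hyperplane fields. Our main result describes this closure completely at the local level: a smooth limit is contact on an open set and a conformal symplectic lamination on the complement, and every such structure is locally a limit. We then find global constraints with no three-dimensional counterpart. The Lee form of a limit foliation of a closed manifold is the logarithmic derivative of a transverse measure, and compact leaves have positive first Betti number. Consequently, the Eliashberg--Thurston approximation theorem fails in this topology for every symplectic foliation of positive entropy, and for every taut one on a manifold with $b_1=0$. In the positive direction, we exhibit a symplectic mapping torus that is a limit, and we show that the confoliation defined by a surface bundle over a contact manifold deforms to contact structures unless the fibers are spheres.
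\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

A plane field $\ker\alpha$ on an oriented $3$-manifold is a positive \emph{confoliation} if $\alpha\wedge\d\alpha\ge0$. Two theorems of Eliashberg and Thurston \cite{ET} identify confoliations with the limits of contact structures. First, a smooth plane field that is a $C^0$-limit of positive contact structures is a confoliation. Second, on a closed manifold every confoliation is such a limit, apart from the foliation of $S^1\times S^2$ by spheres. The second theorem, extended to $C^0$-foliations in \cite{Bow,KR}, is what brings taut foliations into contact and symplectic topology.

In dimension $2n+1\ge5$, a contact structure $\xi=\ker\alpha$ carries more information than its hyperplane field, namely the conformal symplectic class of $\d\alpha|_\xi$. This class is what ties $\xi$ to its symplectic fillings \cite{MNW}, so one would like an approximation theorem that keeps track of it. The candidates for the role of taut foliations are then foliations with symplectic leaves.

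Earlier work in this direction mostly concerns particular deformations. Altschuler and Wu \cite{AW} deform certain confoliations by a heat flow. The structures of Bourgeois \cite{Bou} on $Y\times\T^2$ are deformations of a confoliation, and Mori \cite{Mor} deforms Mitsumatsu's symplectic foliation of $S^5$. Toussaint \cite[Chapter~2]{Tou} set up convergence in the space of almost contact structures and gave examples of foliations that cannot be approximated. Linear deformations of conformal symplectic foliations are studied in \cite{Tou,BM,GT}. Cardona and Gironella \cite{CG} defined contact approximations of confoliations with symplectic data, verified the definition on a range of examples, and pointed out that a general approximation theorem is missing. Gironella and Yu \cite{GY} have since turned to the rigidity statements that should accompany such a theorem.

The present paper asks which structures can be approximated at all.

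\subsection{Contact limits}

All structures are smooth, and all hyperplane fields are cooriented. An \textbf{almost contact structure} on $M^{2n+1}$ is a pair $(\xi,[\mu])$, where $\xi=\ker\alpha$ is a hyperplane field and $\mu$ is a non-degenerate two-form on $\xi$, considered up to multiplication by positive functions. We extend $\mu$ arbitrarily to a two-form on $M$.

\begin{definition}\label{def:limit}
The pair $(\xi,[\mu])$ is a \textbf{contact limit} if there are contact forms $\alpha_m$ and positive functions $f_m$ such that, uniformly on compact sets,
\[
\alpha_m\longrightarrow\alpha
\qquad\text{and}\qquad
f_m\,\alpha_m\wedge\d\alpha_m\longrightarrow\alpha\wedge\mu .
\]
\end{definition}

This is $C^0$-convergence of almost contact structures, as in \cite{Tou}. Nothing is assumed about the size or the derivatives of $f_m$. In dimension three the definition is just $C^0$-approximation by contact structures of a given sign. For a foliation, it is the convergence required in \cite[Section~7]{CG}, in the case where the limit two-form is smooth and non-degenerate.

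By a \textbf{leaf} of $\xi$ we mean a maximal connected integral hypersurface. A non-degenerate two-form $\mu$ on a manifold of dimension at least four is \textbf{conformally symplectic} if $\d\mu=\eta\wedge\mu$ for a closed one-form $\eta$, called its \textbf{Lee form}. Equivalently, $\mu$ is locally a positive multiple of a closed form. A \textbf{symplectic foliation} $(\cF,\omega)$ is a codimension one foliation with a closed non-degenerate two-form along its leaves.

\subsection{Main results}

Our main result replaces the inequality $\alpha\wedge\d\alpha\ge0$ of dimension three.

\begin{theorem}\label{thm:closure}
Let $(\xi=\ker\alpha,[\mu])$ be an almost contact structure on a manifold of dimension at least five. The following are equivalent.
\begin{enumerate}
\item Every point has a neighborhood on which $(\xi,[\mu])$ is a contact limit.
\item One has $\d\alpha|_\xi=c\,\mu|_\xi$ for a function $c\ge0$, the closed set $\{c=0\}$ is a union of leaves, and $\mu$ is conformally symplectic on each of these leaves.
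\end{enumerate}
\end{theorem}

Thus $C^0$-limits satisfy a differential equation, although the convergence controls no derivative of $\mu$. In particular, a foliation that is a contact limit has a leafwise Lee form $\eta$. A transverse Radon measure $\nu$ will be called \textbf{$\eta$-conformal} if the holonomy $h_\gamma$ along leafwise paths satisfies
\[
h_\gamma^*\nu=e^{\int_\gamma\eta}\,\nu .
\]
For $\eta=0$, these are the invariant transverse measures.

\begin{theorem}\label{thm:measure}
Let $\cF$ be a foliation of a manifold of dimension at least five, and assume that some compact set meets every leaf. If $(T\cF,[\mu])$ is a contact limit, then $\cF$ has a non-zero $\eta$-conformal transverse measure, where $\eta$ is the Lee form of $\mu$.
\end{theorem}

For symplectic foliations this is a severe restriction.

\begin{corollary}\label{cor:symplectic}
Let $(\cF,\omega)$ be a symplectic foliation of a closed connected manifold $M$ of dimension at least five, and suppose that $(T\cF,[\omega])$ is a contact limit.
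\begin{enumerate}
\item The foliation has no resilient leaf. Hence its geometric entropy and its Godbillon--Vey class vanish, and it has no exceptional minimal set.
\item The foliation has a non-zero invariant transverse measure. Hence $\omega$ is not leafwise exact. If $\cF$ is taut, then $b_1(M)>0$. If $\cF$ is minimal, then it has no holonomy and $M$ fibers over the circle.
\end{enumerate}
\end{corollary}

Compare this with dimension three, where every taut foliation of a rational homology sphere can be approximated.

The exceptional example $S^1\times S^2$ also becomes a large family. Its correct generalization involves the first Betti number of a leaf, whether or not the leaf contains spheres.

\begin{theorem}\label{thm:leaf}
In dimension at least five, every compact leaf of a contact limit has $b_1>0$. Moreover, if the fibers of a fibration of a closed manifold over the circle form a contact limit for some $[\mu]$, then the fiber admits a symplectic form.
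\end{theorem}

For example, $X\times S^1$ is not a contact limit for \emph{any} choice of $[\mu]$ when $X$ is a K3 surface, a fake projective plane or $S^1\times S^3$. One could suspect at this point that no symplectic foliation of a closed manifold is a contact limit. This is not so.

\begin{prop}\label{prop:examples}
\begin{enumerate}
\item For $n\ge2$, a linear foliation of $\T^{2n+1}$ with a constant leafwise symplectic form is not a contact limit.
\item There is a closed $5$-manifold, fibered over the circle by Kodaira--Thurston manifolds, with a closed two-form $\omega$ that is symplectic on the fibers, such that the resulting symplectic foliation is a contact limit.
\end{enumerate}
\end{prop}

The last result concerns the confoliations that lie between foliations and contact structures. Say that $\xi=\ker\alpha$ has \textbf{constant order} $k$ if $\alpha\wedge\d\alpha^k$ vanishes nowhere and $\alpha\wedge\d\alpha^{k+1}=0$. Then $\cK_\xi=\ker(\d\alpha|_\xi)$ is a transversely contact foliation of dimension $2(n-k)$, the \textbf{characteristic foliation}. Following \cite{CG}, one now asks for conformal convergence along $\cK_\xi$ only.

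\begin{theorem}\label{thm:confoliations}
\begin{enumerate}
\item Let $\xi=\ker\alpha$ have constant order $k$, with $1\le k\le n-2$. Suppose that $\alpha_m\to\alpha$ in $C^1$ and that $f_m\,\alpha_m\wedge\d\alpha_m^{k+1}\to\alpha\wedge\d\alpha^k\wedge\mu$ in $C^0$, where $f_m>0$ and $\mu$ is non-degenerate on $\cK_\xi$. Then $\mu$ is conformally symplectic on the leaves of $\cK_\xi$.
\item Let $\pi\colon M\to Y$ be an oriented bundle of closed connected surfaces over a closed contact manifold $(Y,\zeta)$ of dimension $2n-1\ge3$. The confoliation $\xi=\pi^*\zeta$ is a $C^1$-limit of contact structures if and only if the fibers are not spheres.

In that case there is a smooth family $\xi_s$ with $\xi_0=\xi$ that is contact for $s>0$. Every symplectic filling of $\xi$ in the sense of \cite{CG} is a weak filling of $\xi_s$ for small $s>0$.
\end{enumerate}
\end{theorem}

For $M=Y\times\T^2$, the deformation in the second item is that of Bourgeois \cite{Bou}.

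\medskip

The proofs of Theorems \ref{thm:closure}, \ref{thm:measure} and \ref{thm:leaf} use only the order on a transversal. A contact structure close to a foliation has a holonomy along each leafwise loop. As in \cite[Section~1.3]{ET}, this holonomy moves points downward when the loop bounds a symplectic disk. In leaves of dimension at least four, Gromov's $h$-principle provides such a disk for \emph{every} generic loop of positive area. The holonomy of a small circle can therefore be used as a unit of length on transversals, and all other holonomy maps are almost isometries for this unit.

\begin{remark}
Several ingredients have precedents. That a symplectic sphere in a leaf obstructs approximation goes back to \cite{ET}; see \cite{Tou} for high dimensions. If $\d\alpha|_\xi$ is \emph{exactly} conformal to a closed form, the rigidity of the conformal factor follows by differentiation, as in \cite[Lemma~2.1]{McD}. That area can be moved between complex lines of $\C^n$ at no cost when $n\ge2$ is the idea behind Allcock's isoperimetric inequality for Heisenberg groups \cite{All}. The end of the proof of Theorem~\ref{thm:leaf} is modeled on Thurston's stability theorem \cite{Thu}.
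\end{remark}

\begin{remark}
The description of contact limits is complete only locally: we do not claim that the global conditions above are sufficient. Also, \cite{CG} allows the limit two-form to degenerate, and such approximations are not covered by our obstructions. Rather, our results show that this freedom is needed. For instance, by Theorem~\ref{thm:leaf}, an approximation of $X\times S^1$ with $b_1(X)=0$ cannot have a smooth non-degenerate limit form.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:holonomy} sets up the holonomy of contact approximations, and Section~\ref{sec:surfaces} constructs the symplectic disks and spheres to which it is applied. Theorem~\ref{thm:closure} is proved in Section~\ref{sec:main}. Section~\ref{sec:measures} contains the proofs of Theorem~\ref{thm:measure} and Corollary~\ref{cor:symplectic}, and Section~\ref{sec:leaves} those of Theorem~\ref{thm:leaf} and Proposition~\ref{prop:examples}. Theorem~\ref{thm:confoliations} is proved in Section~\ref{sec:confoliations}.

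\section{Holonomy of contact approximations}\label{sec:holonomy}

\subsection{Connections of positive curvature}

A \textbf{connection} on $B\times I$, where $I$ is an interval with coordinate $z$, is a one-form $\beta=\d z+\lambda$, with $\lambda=\lambda_z$ a family of one-forms on $B$. The projection identifies $\ker\beta$ with $TB$. Under this identification $\d\beta|_{\ker\beta}$ becomes the \textbf{curvature}
\begin{equation}\label{eq:curvature}
F(\lambda)=\d\lambda+\dot\lambda\wedge\lambda ,
\end{equation}
where $\d$ is taken along $B$ and the dot denotes $\partial_z$.

Let $\gamma(s,t)$ be a family of horizontal paths, parametrized by $t$. Put $w=\beta(\partial_s\gamma)$, and write $\partial_s\gamma=Y+w\,\partial_z$ with $Y$ horizontal. Since $\beta(\partial_t\gamma)=0$,
\begin{equation}\label{eq:variation}
\partial_tw=\d\beta(\partial_t\gamma,\partial_s\gamma)=-\d\beta(Y,\partial_t\gamma)+w\,\d\beta(\partial_t\gamma,\partial_z).
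\end{equation}
This is a linear equation for $w$ whose source term is given by the curvature. The next lemma is taken from \cite[Section~1.3]{ET}.

\begin{lemma}\label{lem:positive}
Let $D$ be an oriented disk, possibly with corners. Sweep it out by a piecewise smooth family of based loops $\gamma_s$, from the constant loop to $\partial D$, with non-negative Jacobian. Consider a connection on $D\times I$ with positive curvature. If the horizontal lifts of all the $\gamma_s$ starting at height $z$ exist, then the lift of $\partial D$ ends below $z$.
\end{lemma}

\begin{proof}
In \eqref{eq:variation}, $w$ vanishes at $t=0$, and the source term is non-positive and not identically zero. So at the endpoint $w\le0$ for all $s$, and $w<0$ for some $s$. There, $w$ is the $s$-derivative of the height.
\end{proof}

\subsection{Holonomy along leafwise paths}

Let $(\xi,[\mu])$ be a contact limit of $\xi_m=\ker\alpha_m$. We will use the convergence of conformal classes only in the following form.
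\begin{itemize}
\item[$(*)$] Let $\mathcal P$ be a compact set of oriented $2$-planes in $\xi$ on which $\mu>0$. For $m$ large, $\d\alpha_m>0$ on all oriented $2$-planes in $\xi_m$ that lie in some fixed neighborhood of $\mathcal P$.
\end{itemize}

Fix a vector field $R$ with $\alpha(R)=1$, and let $\varphi^z$ be its local flow. For a map $u\colon B\to M$ with $B$ compact, set $U(x,z)=\varphi^z(u(x))$. Up to positive factors, $U^*\alpha$ and $U^*\alpha_m$ are connections on $B\times(-\delta,\delta)$, for $\delta$ small and $m$ large. The latter converge uniformly to the former.

In particular, a piecewise smooth path $\gamma$ in a leaf has a holonomy $H_m(\gamma)$ with respect to $\xi_m$. It is an increasing map between the orbits of $R$ through the endpoints of $\gamma$, which we parametrize by $z$. For $m$ large it is defined on a fixed neighborhood of $0$. As $\xi$ is smooth, $H_m(\gamma)$ converges uniformly there to the holonomy of $\xi$, which fixes $0$. Concatenation of paths corresponds to composition.

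\begin{lemma}\label{lem:disk-holonomy}
Let $u$ be an immersion of a disk with corners into a leaf, with $u^*\mu>0$. There is $\delta>0$ such that, for all large $m$, one has $H_m(\partial u)(z)<z$ whenever $|z|\le\delta$.
\end{lemma}

\begin{proof}
Along $z=0$, the horizontal planes of $U^*\alpha$ are mapped to the tangent planes of $u$. Hence, on some $D\times[-\delta',\delta']$, they are mapped to planes on which $\mu>0$. By $(*)$, the connection $U^*\alpha_m$ has positive curvature there for $m$ large. For $\delta$ small and $m$ large, the lifts of the loops $\gamma_s$ starting at $|z|\le\delta$ stay in this region, so Lemma~\ref{lem:positive} applies.
\end{proof}

\begin{corollary}\label{cor:no-sphere}
A leaf of a contact limit contains no immersed sphere on which $\mu>0$.
\end{corollary}

\begin{proof}
Applying Lemma~\ref{lem:disk-holonomy} to the two hemispheres, the holonomy along the equator and its inverse would both move points downward.
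\end{proof}

\section{Symplectic disks and spheres}\label{sec:surfaces}

\subsection{Disks with prescribed boundary}

Call a loop in a manifold with a two-form $\mu$ \textbf{admissible} if it is a smooth immersion except at finitely many corners, and if at each corner the two tangent vectors satisfy $\mu(v_-,v_+)\ne0$.

We use the relative $h$-principle for isosymplectic immersions, \cite[Section~3.4.2]{Gro} and \cite[Section~16.4]{EM}, in the following special case. Let $(X,\omega)$ be a symplectic manifold of dimension at least four and $\sigma$ an area form on the disk $D$. Let $u_0\colon D\to X$ satisfy $u_0^*\omega=\sigma$ near $\partial D$ and $\int_Du_0^*\omega=\int_D\sigma$. Suppose that, from a neighborhood of $\partial D$, the differential $\d u_0$ extends to a bundle map $TD\to u_0^*TX$ pulling $\omega$ back to $\sigma$. Then there is an immersion $u$, equal to $u_0$ near $\partial D$, with $u^*\omega=\sigma$.

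\begin{prop}\label{prop:disks}
Let $(X,\omega)$ be a symplectic manifold of dimension $2n\ge4$, and $\gamma$ an admissible loop bounding a disk of positive area. Then $\gamma$ bounds an immersed disk with corners on which $\omega>0$.
\end{prop}

\begin{proof}
We first place $\gamma$ in a symplectic annulus. In a chart centered at a corner, extend the two arcs to smooth curves $\gamma_\pm$ through the origin. The map $(s,t)\mapsto\gamma_-(s)+\gamma_+(t)$ is a symplectic immersion near the origin, and its image contains both arcs. Away from the corners, thicken $\gamma$ in the direction of a vector field $v$ with $\omega(\dot\gamma,v)>0$. This condition is convex, so the pieces can be patched. We obtain an immersed annulus, oriented by $\omega$, with $\gamma$ as its core.

Let $\gamma'$ be a smooth curve in the annulus, to the left of the core. If it is close enough to $\gamma$, it still bounds a disk $u_0$ of positive area, and we can assume that $u_0$ follows the annulus near its boundary. Choose an area form $\sigma$ with the same integral as $u_0^*\omega$, and equal to it near the boundary. The space of pairs $(v,v')$ in $\R^{2n}$ with $\omega(v,v')=1$ is homotopy equivalent to $S^{2n-1}$, hence simply connected. So the required bundle map exists, and the $h$-principle fills $\gamma'$ with a symplectic disk. It remains to add the strip between $\gamma$ and $\gamma'$.
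\end{proof}

Suppose now that $\mu$ is conformally symplectic on a leaf $L$, and let $\gamma$ be a loop in $L$ based at $x$. On the universal cover of $L$, let $\omega=e^{-\int\eta}\mu$ be the closed multiple of $\mu$ that agrees with $\mu$ at a lift of $x$. The \textbf{action} of a disk bounded by $\gamma$ is minus the $\omega$-area of its lift. Applying Proposition~\ref{prop:disks} in the universal cover, to $\gamma$ or to its inverse, and then Lemma~\ref{lem:disk-holonomy}, we get our main tool.

\begin{corollary}\label{cor:comparison}
Let $(\xi,[\mu])$ be a contact limit in dimension at least five, and let $\gamma$ be an admissible loop in a leaf on which $\mu$ is conformally symplectic. If $\gamma$ bounds a disk of positive action, there is $\delta>0$ such that
\[
H_m(\gamma)(z)>z\qquad\text{for }|z|\le\delta\text{ and all large }m .
\]
If it bounds a disk of negative action, the opposite inequality holds.
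\end{corollary}

This fails in dimension three, where a loop of positive area need not bound a positive disk.

\subsection{Spheres in the non-closed case}

\begin{prop}\label{prop:spheres}
Let $\mu$ be a non-degenerate two-form on a manifold of dimension $2n\ge4$. If $\mu$ is not conformally symplectic, then there is an immersed sphere on which $\mu>0$.
\end{prop}

\begin{proof}
We start with a criterion. Suppose that, after multiplying by a positive function, we have in some chart
\[
\mu=\omega_0+\mu_k+O(|x|^{k+1}),
\]
where $\omega_0$ is constant and the coefficients of $\mu_k$ are homogeneous of degree $k\ge1$. Suppose also that there is an immersion $u\colon S^2\to\R^{2n}$ with $u^*\omega_0=0$ and $\int u^*\mu_k\ne0$. Orient $S^2$ so that this integral is positive, and choose a one-form $\beta$ with $u^*\mu_k+\d\beta>0$. As $u$ is an immersion, there is a vector field $V$ along $u$ with $\omega_0(V,\d u(\cdot))=\beta$. The immersions $u_r=r(u+r^kV)$ satisfy
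\[
u_r^*\mu=r^{k+2}\bigl(u^*\mu_k+\d\beta\bigr)+O(r^{k+3}),
\]
which is positive for small $r>0$.

\emph{The case $n\ge3$.} If $\d\mu=\eta\wedge\mu$ everywhere, then $\d\eta\wedge\mu=0$, so $\d\eta=0$. Hence there is a point where $\d\mu$ is not divisible by $\mu$. The three-forms that vanish on all isotropic $3$-planes are exactly the multiples of $\mu$, so at this point $\d\mu$ is non-zero on some isotropic $3$-plane. By Stokes' theorem, a round sphere in that plane satisfies the criterion with $k=1$.

\emph{The case $n=2$.} Here $\d\mu=\eta\wedge\mu$ always holds for a unique $\eta$, and $\d\eta\wedge\mu=0$. Center a chart at a point where $\kappa:=\d\eta\ne0$, and regard $\kappa$ as a constant form. Multiplying $\mu$ by a function adds an exact form to $\eta$, so we can make $\eta$ vanish at the origin. The linear part of $\mu$ is then closed, and a quadratic change of coordinates removes it.Let $E$ be the Euler vector field. After multiplying by the exponential of a quadratic function, the linear part of $\eta$ is $\eta_1=\frac12\iota_E\kappa$. Now $\mu=\omega_0+\mu_2+O(|x|^3)$ with $\d\mu_2=\eta_1\wedge\omega_0$. Cartan's formula gives, modulo exact forms,
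\[
\mu_2=\tfrac14\iota_E\d\mu_2=-\tfrac14\,\eta_1\wedge\iota_E\omega_0 .
\]
On a Lagrangian sphere we have $\iota_E\omega_0=\d S$ for a function $S$, and therefore $\int\mu_2=-\frac14\int S\kappa$.

Since $\kappa\wedge\omega_0=0$, the form $\kappa$ is not a multiple of $\omega_0$, so it is non-zero on some Lagrangian plane. Take linear symplectic coordinates $(q,p)$ in which this plane is $\{p=0\}$. Consider the Whitney sphere
\[
(q,p)=(x,\eps tx),\qquad (x,t)\in\R^2\times\R,\quad |x|^2+t^2=1 .
\]
It is an immersed Lagrangian sphere, with $S=\eps(t-t^3/3)$. By Stokes' theorem,
\[
\int S\kappa=\eps\,\kappa(\partial_{q_1},\partial_{q_2})\int_{B^3}(1-t^2)\,\d x_1\d x_2\d t+O(\eps^2).
\]
This is non-zero for small $\eps>0$, so the criterion holds with $k=2$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We now prove Theorem~\ref{thm:closure}.

\subsection{The conditions are necessary}

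The statement is local, so assume that $(\xi,[\mu])$ is a contact limit.

Let $P\subset\xi_p$ be an oriented plane on which $\mu>0$. We claim that $\d\alpha\ge0$ on $P$. Take a small disk $u$ tangent to $P$ at $p$, and let $U$ be as in Section~\ref{sec:holonomy}. By $(*)$, the connections $U^*\alpha_m$ have positive curvature on a fixed neighborhood of the point over $p$. If $\d\alpha<0$ on $P$, then $U^*\alpha$ has negative curvature near that point. By Lemma~\ref{lem:positive}, the holonomy along a fixed small loop then moves $0$ upward for $U^*\alpha$ and downward for all $U^*\alpha_m$ with $m$ large. This contradicts the convergence of holonomies.

Every isotropic plane is a limit of $\mu$-positive planes, with either orientation. So $\d\alpha$ vanishes on all isotropic planes, that is, every vector of $\xi$ is an eigenvector of $\mu^{-1}\d\alpha$. Hence $\d\alpha|_\xi=c\,\mu|_\xi$, and $c\ge0$ by the claim.

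Write $\d\alpha=c\mu+\alpha\wedge\kappa$. Differentiating and restricting to $\xi$ gives
\[
\d c\wedge\mu=-c\,(\d\mu+\mu\wedge\kappa)\qquad\text{on }\xi .
\]
As $n\ge2$, the wedge product with $\mu$ is injective on one-forms. So locally $|\d c(v)|\le Cc\,|v|$ for $v\in\xi$. By Gronwall's inequality, $c$ vanishes either everywhere or nowhere along a path tangent to $\xi$.

Now suppose $c(p)=0$. Near $p$, view $\xi$ as a connection over a ball, and lift the radii horizontally from $p$. The curvature vanishes along these lifts, so \eqref{eq:variation} shows that the hypersurface they sweep out is tangent to $\xi$. Thus $\{c=0\}$ is a union of leaves. By Corollary~\ref{cor:no-sphere} and Proposition~\ref{prop:spheres}, $\mu$ is conformally symplectic on each of them.

\subsection{The conditions are sufficient}

Near a point where $c>0$, the pair $(\xi,[\mu])$ is itself a contact structure. Near a point where $c=0$, view $\xi$ as a connection over a ball $B$. Choose the vertical coordinate $z$ to be constant along the horizontal lifts of the radii. After rescaling,
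\[
\alpha=\d z+\lambda,\qquad \lambda(E)=0,\qquad F(\lambda)=c\mu ,
\]
where $E$ is the Euler field of $B$ and $\mu=\mu_z$ is regarded as a family of two-forms on $B$. The set $\{c=0\}$ has the form $B\times K$, and $\lambda_z=0$ for $z\in K$.

Since $c\ge0$, we also have $\dot c=0$ on $B\times K$. Differentiating \eqref{eq:curvature} in $z$ gives $\d\dot\lambda_z=0$ for $z\in K$. A closed one-form on $B$ that annihilates $E$ is zero, so $\dot\lambda_z=0$ for $z\in K$.

Apply to $\d\mu_z$ a smooth left inverse of the wedge product with $\mu_z$. This gives a smooth family of one-forms $\eta_z$, equal to the Lee form for $z\in K$. Let $g_z$ be the integral of $\eta_z$ along the radii, and put $f=e^{-g}$. Let $\ell_z$ be the image of $f\mu_z$ under the homotopy operator of the Poincar\'e lemma. These objects are smooth on all of $B\times I$, and $\d\ell_z=f\mu_z$ for $z\in K$. Then
\[
F(\lambda+s\ell)=c\mu+sG+s^2\,\dot\ell\wedge\ell,
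\qquad
G=\d\ell+\dot\lambda\wedge\ell+\dot\ell\wedge\lambda ,
\]
and $G=f\mu$ on $B\times K$. For $s>0$ we get
\[
\frac{F(\lambda+s\ell)}{c+sf}-\mu=\frac{s}{c+sf}\,(G-f\mu)+O(s).
\]
The factor $s/(c+sf)$ is bounded. It tends to zero uniformly on compact sets disjoint from $B\times K$, while $G-f\mu$ is small near $B\times K$. So the right-hand side tends to zero uniformly on compact sets. On a smaller neighborhood, the forms $\alpha+s\ell$ are therefore contact for small $s>0$, and they converge to $(\xi,[\mu])$ as $s\to0$. \qed

\section{Transverse measures}\label{sec:measures}

In this section $\xi=T\cF$, and $(\xi,[\mu])$ is a contact limit. By Theorem~\ref{thm:closure}, $\mu$ has a leafwise Lee form $\eta$.

\begin{example}
Suppose that $\d\alpha=\eta\wedge\alpha$, and that $\mu=\d\lambda-\eta\wedge\lambda$ is leafwise non-degenerate. Then the linear deformation $\alpha+s\lambda$ converges to $(T\cF,[\mu])$; see \cite{Tou,BM}. In this case the measure of Theorem~\ref{thm:measure} can be taken to be $\alpha$ itself. In general we have to extract it from the contact structures.
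\end{example}

\subsection{Measuring transversals with a small loop}

Through any point choose a small embedded circle $c$ in its plaque, bounding a disk of positive action. Let $J$ be a short open arc of the orbit of $R$ through that point. For $x\in\overline J$, slide $c$ along $R$ to a loop $c_x$ in the plaque of $x$. Its action $a(x)$ is continuous in $x$, and positive if $J$ is short.

The loops $c_x$ lie on the same cylinder of orbits of $R$, so they all have the same $\xi_m$-holonomy $T_m$. It converges uniformly to the identity. By Corollary~\ref{cor:comparison} and compactness, $T_m(x)>x$ on $\overline J$ for $m$ large. Let $x_0<x_1<\cdots$ be the $T_m$-orbit of the lower endpoint of $J$, continued until it leaves $J$. Set
\[
\nu_m=\sum_i a(x_i)\,\delta_{x_i}.
\]

Since a compact set meets every leaf, we can choose finitely many such arcs, together with relatively compact open subarcs whose union still meets every leaf. Let $\cT$ and $\cT'$ be the disjoint unions of the arcs and of the subarcs. We regard $a$, $T_m$ and $\nu_m$ as defined on $\cT$.

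\begin{lemma}\label{lem:counting}
Let $\gamma$ be a leafwise path from $x\in\cT$ to $x'\in\cT$, with holonomy $h$. Put $\rho=\exp\int_\gamma\eta$, and let $0<\eps<1$. Then $x$ has a neighborhood $W\subset\cT$ with the following property. For every compact $K\subset W$ and every neighborhood $O$ of $h(K)$,
\[
\nu_m(O)\ge(1-\eps)\,\rho\,\nu_m(K)\qquad\text{for all large }m .
\]
\end{lemma}

\begin{proof}
Choose positive integers $p,q$ with
\[
(1-\eps/2)\,\rho\,q\,a(x)<p\,a(x')<\rho\,q\,a(x).
\]
Consider the loop that follows $\gamma$, runs $p$ times along $c_{x'}$, returns along $\gamma$, and runs $q$ times backward along $c_x$. After a homotopy of $\gamma$ with fixed endpoints, it is admissible. It bounds a disk of action $\rho^{-1}p\,a(x')-q\,a(x)<0$. Writing $h_m=H_m(\gamma)$, Corollary~\ref{cor:comparison} gives
\begin{equation}\label{eq:steps}
T_m^p\circ h_m<h_m\circ T_m^q
\end{equation}
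on a fixed neighborhood $W$ of $x$, for $m$ large. Shrink $W$ so that
\[
p\inf_{h(W)}a\ge(1-\eps)\,\rho\,q\sup_Wa .
\]
We may assume that $O\subset h(W)$.

Cut the arc containing $x$ into the blocks $[x_{jq},x_{(j+1)q})$. Their lengths tend to zero, and $h_m\to h$. So for $m$ large, the blocks that meet $K$ lie in $W$, and their images under $h_m$ are disjoint subsets of $O$. Each of these blocks has mass at most $q\sup_Wa$. By \eqref{eq:steps}, its image contains an interval $[y,T_m^py)$, which contains exactly $p$ atoms of $\nu_m$. The image thus has mass at least $p\inf_{h(W)}a$. Summing over the blocks proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Let $N_m=\nu_m(\overline{\cT'})$, which is positive for $m$ large. Every point of $\cT$ is joined to $\cT'$ by a leafwise path. By Lemma~\ref{lem:counting}, the measures $\nu_m/N_m$ are therefore uniformly bounded on each compact subset of $\cT$. A subsequence converges weakly to a Radon measure $\nu$. It is non-zero, because $\nu(\overline{\cT'})\ge1$.

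In the setting of Lemma~\ref{lem:counting}, let $K_0\subset W$ be compact. Apply the lemma to a small compact neighborhood $K$ of $K_0$, pass to the limit, and let $K$ and $O$ shrink to $K_0$ and $h(K_0)$. This gives
\[
\nu(h(K_0))\ge(1-\eps)\,\rho\,\nu(K_0).
\]
Such an inequality holds near every point of the domain of $h$ and for every $\eps$, and $\rho$ depends continuously on the point. Hence $h^*\nu\ge e^{\int_\gamma\eta}\nu$. The same inequality for the reversed path gives equality. Since $\cT$ meets every leaf, $\nu$ defines an $\eta$-conformal transverse measure.
\end{proof}

\subsection{Symplectic foliations}

\begin{proof}[Proof of Corollary~\ref{cor:symplectic}]
Here $\eta=0$. Suppose that $\cF$ has a resilient leaf. After possibly reversing the orientation of a transversal, this means the following. There are a compact transverse interval $I=[x,y]$, a holonomy map $f\colon I\to I$ whose iterates contract $I$ to $x$, and a holonomy germ $g$ that sends $x$ to an interior point of $I$. For $k$ large, the maps $h_1=gf^k$ and $h_2=fgf^k$ send $I$ to disjoint subsets of its interior.

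Let $M'$ be the union of the leaves that meet the interior of $I$. It is open, and it contains $I$, because $h_1(I)$ lies in the interior of $I$. So Theorem~\ref{thm:measure} applies to $M'$ and gives an invariant transverse measure with $0<\nu(I)<\infty$. This is impossible, since
\[
\nu(I)\ge\nu(h_1I)+\nu(h_2I)=2\nu(I).
\]
The rest of the first item is classical. Positive entropy \cite{GLW}, a non-zero Godbillon--Vey class (Duminy), and an exceptional minimal set (Sacksteder) each force a resilient leaf; see \cite{CC}.

For the second item, apply Theorem~\ref{thm:measure} to $M$. The invariant measure defines a foliation cycle \cite{Sul}. This cycle is positive on $\omega^n$, so $\omega$ is not leafwise exact. It also has positive intersection with any closed positive transversal that meets its support, so $b_1(M)>0$ if $\cF$ is taut. If $\cF$ is minimal, the measure has full support and no atoms. A holonomy germ with a fixed point is then the identity, and $M$ fibers over the circle by the theorems of Sacksteder and Tischler \cite{CC}.
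\end{proof}

\section{Compact leaves and examples}\label{sec:leaves}

\subsection{Compact leaves}

\begin{proof}[Proof of Theorem~\ref{thm:leaf}]
Suppose that $L$ is a compact leaf with $b_1(L)=0$. By Theorem~\ref{thm:closure}, $\mu$ is conformally symplectic on $L$. Its Lee form is exact, so we may assume that $\mu|_L=\omega$ is symplectic. We will show that $[\omega]=0$, which is absurd.

Take a finite cell structure on $L$ with one vertex $x$. Represent the edges by loops $g_1,\dots,g_r$, immersed except at $x$, whose $2r$ tangent vectors at $x$ are pairwise non-orthogonal for $\omega$. Each $2$-cell gives a disk bounded by a reduced word $w_j$ in the $g_i$. Let $a_j$ be its action. The cellular cochain $a=(a_j)$ represents $-[\omega]$. The cellular coboundary $\mathsf d$ is injective on real $1$-cochains, because $b_1(L)=0$.

Fix a small $\eps>0$ and an integer $p\ge1/\eps$, and put $\tau=\eps/p$. Let $c$ be a small circle through $x$ of action $\tau$, whose tangent at $x$ is non-orthogonal to all the previous ones. Write $T=H_m(c)$, and denote the holonomy $H_m$ of a word by the word itself. We apply Corollary~\ref{cor:comparison} to finitely many admissible loops. For some $\delta>0$ and all large $m$, the following hold on $[-\delta,\delta]$:
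\begin{equation}\label{eq:relations}
T>\mathrm{id},\qquad
g\circ T^p<T^{p+1}\circ g\quad\text{for }g=g_i^{\pm1},\qquad
T^{k_j^-}<w_j<T^{k_j^+}.
\end{equation}
Here $k_j^-<a_j/\tau<k_j^+$ are non-zero integers within distance $2$ of $a_j/\tau$.

Define a non-decreasing function $N$ near $0$ by
\[
N(z)=k\tau\quad\text{if }T^k(0)\le z<T^{k+1}(0).
\]
It satisfies $N(Tz)=N(z)+\tau$. We will evaluate it only at points lying between images of $0$ under words in $c$ and the $g_i$ whose length is bounded independently of $m$. These points tend to $0$ as $m\to\infty$, so \eqref{eq:relations} applies to them.

\emph{The generators are almost isometries.} Let $z\le z'$ and $g=g_i^{\pm1}$, and put $e=N(z')-N(z)$ and $e'=N(gz')-N(gz)$. Let $l\ge0$ be the least integer with $T^{lp}z\ge z'$. Then $(l-1)p\tau\le e$. By \eqref{eq:relations}, $N(gT^py)\le N(gy)+(p+1)\tau$. Applying this at the points $y=T^{ip}z$ with $0\le i<l$, we get
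\[
e'\le l(p+1)\tau\le(1+\eps)e+2\eps .
\]
The same inequality for $g^{-1}$ bounds $e$ in terms of $e'$, and together they give $|e'-e|\le\eps(e+2)$. Taking one of the two points to be $0$,
\begin{equation}\label{eq:additive}
|N(gz)-N(z)-N(g0)|\le\eps\,(|N(z)|+2).
\end{equation}

\emph{Conclusion.} Let $b$ be the $1$-cochain $b_i=N(g_i0)$. Below, $C$ denotes constants that depend on the words $w_j$ and on $a$, but not on $\eps$ or $m$. From \eqref{eq:additive} with $g=g_i^{-1}$ and $z=g_i0$, we have $|N(g_i^{-1}0)+b_i|\le\eps(|b|+2)$. Induction on the length of a word then gives
\[
|N(w_j0)-(\mathsf db)_j|\le C\eps(|b|+1).
\]
On the other hand, $|N(w_j0)-a_j|\le2\tau$ by \eqref{eq:relations}. Therefore
\[
|\mathsf db-a|\le C\eps(|b|+1).
\]
Since $\mathsf d$ is injective, for small $\eps$ this first implies $|b|\le C$, and then $|\mathsf db-a|\le C\eps$. As $\eps$ is arbitrary, $a$ lies in the image of $\mathsf d$. So $[\omega]=0$, and the first statement follows.

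For the second statement, Theorem~\ref{thm:measure} gives a non-zero $\eta$-conformal measure $\nu$ on the base circle. The holonomy along a loop $\gamma$ in a fiber is the identity. Hence $\exp\int_\gamma\eta=1$ for $\nu$-almost every fiber, and by continuity for every fiber over the support of $\nu$. On such a fiber $\eta$ is exact, so a multiple of $\mu$ is symplectic.
\end{proof}

\subsection{Tori and a nilmanifold}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
(1) Identify the universal cover linearly with $\C^n\times\R$, so that the leaves are horizontal and the leafwise form is the standard form $\omega_0$. An approximating contact structure lifts to a connection of bounded slope, so all horizontal lifts exist. Its curvature is everywhere a positive multiple of a form that is $\eps_m$-close to $\omega_0$, where $\eps_m\to0$.

Let $c$ be a circle through the origin in a complex line, of action $1$. Let $\Psi$ be multiplication by $2i$. The loop $\Psi c$, followed by $c$ traversed three times backward, is admissible and has action $4-3>0$. By Proposition~\ref{prop:disks}, its inverse bounds an immersed symplectic disk $u$.

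The map $\Psi$ is a similarity and multiplies $\omega_0$ by $4$. So we can fix one large $m$ for which the curvature is positive on all the disks $\Psi^ju$, $j\ge0$, and on all complex lines. Lemma~\ref{lem:positive} gives $H_m(\Psi^{j+1}c)>H_m(\Psi^jc)^3$ on all of $\R$. Hence
\[
H_m(\Psi^jc)\ge H_m(c)^{3^j}.
\]
Every translate of $c$ has strictly upward holonomy, so by compactness of the torus $H_m(c)$ moves all points upward by at least some $\delta>0$. Thus $H_m(\Psi^jc)$ moves points by at least $3^j\delta$. But the slope is bounded and $\Psi^jc$ has length $O(2^j)$. This is a contradiction for large $j$.

(2) Consider the nilpotent Lie algebra whose dual has a basis $e_1,\dots,e_5$ with
\[
\d e_1=\d e_2=\d e_3=0,\qquad
\d e_4=e_1\wedge e_2,\qquad
\d e_5=e_4\wedge e_2+e_1\wedge e_3 .
\]
Its structure constants are rational, so it defines a closed nilmanifold $M$ on which $e_1$ has rational periods. The leaves of $\ker e_1$ are the fibers of a fibration over the circle, and they are Kodaira--Thurston manifolds. The form
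\[
\omega=e_5\wedge e_2+e_4\wedge e_3
\]
is closed on $M$ and symplectic on the fibers. Let
\[
\alpha_s=e_1-s\,e_4+s^2e_5 .
\]
On $\ker\alpha_s$ we have $e_1=s\,e_4-s^2e_5$. Substituting this in $\d\alpha_s=-s\,e_1\wedge e_2+s^2(e_4\wedge e_2+e_1\wedge e_3)$, the terms of order $s^2$ cancel and
\[
\d\alpha_s=s^3\,(\omega-s\,e_5\wedge e_3)\qquad\text{on }\ker\alpha_s .
\]
So $\alpha_s$ is contact for $s>0$, and $s^{-3}\alpha_s\wedge\d\alpha_s\to e_1\wedge\omega$ as $s\to0$.
\end{proof}

\section{Confoliations of constant order}\label{sec:confoliations}

We finish with the proof of Theorem~\ref{thm:confoliations}.

\subsection{Spheres in the characteristic leaves}

A transversal to $\cK_\xi$ is now a contact manifold, and has no order. We use instead the following theorem of Chernov and Nemirovski \cite{CN}; see also \cite{CFP}. \emph{If $\Lambda$ is a closed connected manifold, a non-negative Legendrian isotopy in $J^1\Lambda$ from the zero section to itself is constant.}

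\begin{lemma}\label{lem:legendrian}
Let $(Q,\zeta)$ be a contact manifold of dimension at least three. Then $\zeta\oplus TS^2$ is not a limit of contact structures on $Q\times S^2$ for $C^1$-convergence on compact sets.
\end{lemma}

\begin{proof}
Suppose that $\xi_m=\ker\alpha_m$ is such a sequence. We work over a relatively compact part of $Q$, with $m$ large. Each slice $Q\times\{y\}$ is then a contact submanifold. Let $\cH_m\subset\xi_m$ be the $\d\alpha_m$-orthogonal of $\xi_m\cap TQ$. This plane field converges uniformly to $TS^2$. Parallel transport along $\cH_m$ preserves the contact structures of the slices. Since $\xi_m$ is contact, $\d\alpha_m$ is nowhere zero on $\cH_m$.

Fix $y_0\in S^2$ and a Legendrian sphere $\Lambda\subset Q$, with a standard neighborhood $W\subset J^1\Lambda$. By Gray's argument, there are contact embeddings $\iota_m$ of $W$ into the slice over $y_0$, equipped with $\xi_m\cap TQ$, which converge uniformly to the inclusion. Sweep out $S^2$ once, with non-negative Jacobian, by loops $\gamma_s$ based at $y_0$, where $\gamma_0$ and $\gamma_1$ are constant. Parallel transport of $\iota_m(\Lambda)$ along $\gamma_s$ gives a loop of Legendrian spheres $\Lambda_s$. For $m$ large, it stays in $\iota_m(W)$.

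Let $w$ be the value of $\alpha_m$ on the $s$-derivative of the horizontal lifts. The computation \eqref{eq:variation} applies, with $\partial_z$ replaced by the Reeb field of the slices. The component of the $s$-derivative in $\xi_m\cap TQ$ contributes nothing, by the definition of $\cH_m$. So $w$ solves a linear equation whose source term has constant sign and is not identically zero. After possibly reversing $s$, the loop $\Lambda_s$ is non-negative and non-constant. This contradicts the theorem above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:confoliations}\,(1)]
Suppose that $\mu$ is not conformally symplectic on some leaf of $\cK_\xi$. By Proposition~\ref{prop:spheres}, this leaf contains an immersed sphere on which $\mu>0$. The sphere is simply connected, so it extends to an immersion $U\colon Q\times S^2\to M$, where $Q$ is a small $(2k+1)$-ball, each $\{q\}\times S^2$ is mapped into a leaf, and each $Q\times\{y\}$ is mapped to a transversal.

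As $\xi$ is invariant along $\cK_\xi$, we have $U^*\xi=\zeta\oplus TS^2$ for a contact structure $\zeta$ on $Q$. If $Q$ is small, $U^*(\alpha\wedge\d\alpha^k\wedge\mu)$ is a volume form. So $U^*\alpha_m$ is contact for $m$ large, contradicting Lemma~\ref{lem:legendrian}.
\end{proof}

\subsection{Surface bundles}

\begin{proof}[Proof of Theorem~\ref{thm:confoliations}\,(2)]
If the fibers are spheres, Lemma~\ref{lem:legendrian} applies in a local trivialization. Assume from now on that they have positive genus. Let $\alpha$ denote both a contact form for $\zeta$ and its pullback to $M$.

Let $A$ and $B$ be one-forms on $M$, with $A$ closed on the fibers, and set $\alpha_s=\alpha+sA+s^2B$. The terms of order $0$ and $1$ in $\alpha_s\wedge\d\alpha_s^n$ vanish, and
\begin{gather*}
\alpha_s\wedge\d\alpha_s^n=ns^2\bigl(\alpha\wedge\d\alpha^{n-1}\wedge\d B+\Theta\bigr)+O(s^3),\\
\Theta=\tfrac{n-1}{2}\,\alpha\wedge\d\alpha^{n-2}\wedge\d A^2+\d\alpha^{n-1}\wedge A\wedge\d A .
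\end{gather*}
The restrictions of $\d B$ to the fibers can be any smooth family of two-forms of integral zero. So it is enough to find $A$ such that the fiber integral $\pi_*\Theta$ is positive.

Let $\mathcal V\to Y$ be the flat bundle of the groups $H^1(\pi^{-1}(y);\R)$. Denote by $\nabla$ its flat connection and by $\sigma$ minus the intersection form. The form $A$ defines a section $\phi$ of $\mathcal V$, and every section arises in this way. In a local trivialization, $A=\sum\phi_ic_i+\d h+A'$, where the $c_i$ are fixed closed forms on the fiber and $A'$ vanishes on the fibers. By Stokes' theorem, $h$ and $A'$ do not contribute to $\pi_*(A\wedge\d A)$. Hence
\[
\pi_*(A\wedge\d A)=\sigma(\phi,\nabla\phi),\qquad
\pi_*(\d A^2)(v,v')=2\,\sigma(\nabla_v\phi,\nabla_{v'}\phi).
\]
Let $R$ be the Reeb field on $Y$, let $J$ be a compatible complex structure on $\zeta$, and let $(v_j)$ be a unitary frame of $\zeta$. We obtain
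\begin{equation}\label{eq:fiber-integral}
\pi_*\Theta=\Bigl(\sigma(\phi,\nabla_R\phi)+\sum_j\sigma(\nabla_{v_j}\phi,\nabla_{Jv_j}\phi)\Bigr)\,\alpha\wedge\d\alpha^{n-1}.
\end{equation}

Choose a complex structure $i$ on $\mathcal V$ compatible with $\sigma$, and a unitary connection $\nabla^0$. Put $\nabla^K=\nabla^0-iK\alpha$. The theorem of Ibort, Mart\'inez Torres and Presas \cite{IMP} (see also \cite{Moh}) provides constants $C,\eps>0$ and, for every large integer $K$, a section $\phi$ with
\[
|\phi|\le C,\qquad
|\nabla^K\phi|\le C\sqrt K,\qquad
|\bar\partial_\zeta\phi|\le C,\qquad
K|\phi|^2+\sum_j|\nabla^K_{v_j}\phi|^2\ge\eps K .
\]
Here $\bar\partial_\zeta\phi$ is the antilinear part of $\nabla^K\phi|_\zeta$, and the last inequality follows from uniform transversality along $\zeta$. Since $\nabla-\nabla^0$ is bounded,
\[
\nabla_R\phi=iK\phi+O(\sqrt K),\qquad
\nabla_{Jv_j}\phi=i\nabla_{v_j}\phi+O(1).
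\]
The coefficient in \eqref{eq:fiber-integral} is thus at least $\eps K-O(\sqrt K)$, which is positive for $K$ large. With this choice, $\xi_s=\ker\alpha_s$ is contact for small $s>0$.

Finally, let $\Omega$ be the restriction to $M$ of the symplectic form of a filling of $\xi$. By definition, $\Omega$ is positive on the fibers, and $P_0(t)=\alpha\wedge(\Omega+t\,\d\alpha)^n$ is positive for all $t\ge0$. The polynomial $P_0$ has degree $n-1$, with positive leading coefficient $n\,\alpha\wedge\d\alpha^{n-1}\wedge\Omega$. Write
\[
\alpha_s\wedge(\Omega+t\,\d\alpha_s)^n=P_s(t)+t^n\,\alpha_s\wedge\d\alpha_s^n,\qquad\deg P_s\le n-1 .
\]
The coefficients of $P_s$ converge uniformly to those of $P_0$, so $P_s>0$ on $[0,\infty)$ for $s$ small. The last term is non-negative. Hence $\Omega+t\,\d\alpha_s$ is non-degenerate on $\xi_s$ for all $t\ge0$, which is the weak filling condition of \cite{MNW}.
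\end{proof}

\end{document}
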